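\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{On quasirandomness and product-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d$ be the least degree of a non-trivial representation of a finite group. By results of Gowers and of Nikolov and Pyber, the largest product-free subset of the group has density between $c/d$ and $d^{-1/3}$. We prove that both bounds are optimal up to an absolute constant, already among simple unitary groups. We also show that, for fixed $q$, the largest product-free subset of $\SL_n(q)$ has density of order $q^{-n/2}$.
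\end{abstract}

\maketitle

\section{Introduction}

The study of product-free sets in arbitrary finite groups, that is, of sets with no solution to $xy=z$, goes back to Babai and S\'os \cite{BaSo}. For a non-trivial finite group $G$, write $\mu(A)=|A|/|G|$ for the density of a subset, $\beta(G)$ for the largest density of a product-free subset, and $d(G)$ for the least degree of a non-trivial complex representation. The group is \emph{$d$-quasirandom} if $d(G)\ge d$. Gowers \cite{Gow} discovered that $\beta(G)$ is small precisely when $d(G)$ is large. The main theorem of Palac\'in \cite[Section 4]{Pal} is a nonstandard form of this equivalence: an ultraproduct of finite groups has no internal product-free set of positive measure if and only if it is ultra quasirandom, if and only if its universal internal compactification is trivial.

That theorem gives no rates, and the best known ones are
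\begin{equation}\label{E:Known}
c\,d(G)^{-1}\le \beta(G)\le d(G)^{-1/3},
\end{equation}
with $c>0$ absolute. The upper bound is \cite[Theorem 3.3]{Gow}. The lower bound is due to Nikolov and Pyber \cite{NikPyb}. It uses the theorem of Kedlaya \cite{Ked1} that $\beta(G)\ge c\,m^{-1/2}$ whenever $G$ acts transitively on $m>1$ points.

As far as we know, neither exponent in \eqref{E:Known} was known to be optimal. Kedlaya \cite{Ked2} showed that the three-set form of the upper bound is tight for sets of unequal sizes, and left open whether it can be sharpened for a single set. Eberhard \cite{Eb} found sets of density about $d^{-1/3}$ with too many solutions to $xy=z$. In the alternating groups, however, $\beta$ has order $d^{-1/2}$. This was proved up to logarithms in \cite{Eb}, and Keevash, Lifshitz and Minzer \cite{KLM} determined the extremal sets.

Our purpose is to give the equivalence its optimal quantitative form. We begin with the upper bound.

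\begin{theorem}\label{T:Upper}
Let $q\ge5$ be an odd prime power. The group $\PSU_4(q)$ is $(q-1)(q^2+1)$-quasirandom and has a symmetric product-free subset of density
$$
\frac{q(q^2+1)}{2(q+1)(q^3+1)}.
$$
Hence, as $d\to\infty$, there are $d$-quasirandom simple groups with product-free subsets of density at least $(\frac12-o(1))d^{-1/3}$.
\end{theorem}

A symmetric product-free set $A$ satisfies $1\notin A^3$. So the threshold $\mu(A)>d^{-1/3}$ for $A^3=G$ in \cite[Corollary 1]{NikPyb} is also optimal, up to a factor $2+o(1)$.

The other extreme occurs when the field is fixed and the rank grows.

\begin{theorem}\label{T:Lower}
For every odd prime power $q$ there is $C_q$ such that, for all $n\ge2$,
$$
c\,q^{-n}\le\beta(\SU_n(q))\le C_q\,q^{-n}.
$$
\end{theorem}

Here $d(\SU_n(q))$ has order $q^n$. Together, the two theorems give our main result.

\begin{cor}\label{C:Main}
Up to absolute constant factors, for all $d\ge1$,
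$$
\sup_{d(G)\ge d}\beta(G)\asymp d^{-1/3}\qquad\text{and}\qquad \inf_{d(G)\le d}\beta(G)\asymp d^{-1}.
$$
For large $d$, both orders of magnitude are attained by simple groups.
\end{cor}

The method also applies to special linear groups. For these, Gowers' bound is $O(q^{-(n-1)/3})$, and Evra, Kindler and Lifshitz \cite{EKL} proved that a large product-free set has a density increment on a coset of a stabilizer.

\begin{theorem}\label{T:SL}
For every prime power $q$ there is $C_q$ such that, for all $n\ge 2$,
$$
c\,q^{-n/2}\le\beta(\SL_n(q))\le C_q\,q^{-n/2}.
$$
\end{theorem}

We do not determine the best constant in Gowers' bound, which we only place asymptotically between $1/2$ and $1$. Nor do we obtain anything new for $\mathrm{PSL}_2(q)$.

Theorem \ref{T:Upper} is proved in Section \ref{S:Quad}. Sections \ref{S:Mom} and \ref{S:Small} prepare the proofs of the remaining results, which are given in Section \ref{S:Rank}. The reduction to a permutation representation follows an idea of Ellis and Green used in \cite{Eb}, and the division into a spread case and a structured case follows \cite{KLM}. Two new difficulties arise. The unitary groups have representations much smaller than any permutation representation. Moreover, the permutation representation on vectors has several invariant bases, whose interaction makes the three-set analogue of Theorem \ref{T:SL} false (Example \ref{Ex}).

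\section{Quadrangles and product-free sets}\label{S:Quad}

Alon \cite{Al} constructed triangle-free graphs that meet the spectral bound analogous to Gowers' theorem. Conlon \cite{Con}, building on Dudek and R\"odl \cite{DuRo}, obtained nearly optimal ones by splitting the lines of a generalized polygon at random. We split equivariantly, in a quadrangle whose automorphism group is as quasirandom as the problem requires.

Let $G=\SU_4(q)$ act on the Hermitian space $\F_{q^2}^4$, and call a totally isotropic subspace of dimension $2$ a \emph{plane}. The following facts are standard. There are $(q+1)(q^3+1)$ planes, permuted transitively by $G$. Each plane contains $q^2+1$ one-dimensional subspaces, and each of these lies in $q+1$ planes. The stabilizer of a plane $E$ induces at least $\SL(E)$ on it.

\begin{lemma}\label{L:Triangle}
Three distinct planes that pairwise intersect non-trivially have a common non-zero vector.
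\end{lemma}
\begin{proof}
Otherwise the three pairwise intersections are distinct one-dimensional subspaces. They are isotropic and pairwise orthogonal, so they span a totally isotropic subspace. This subspace contains all three planes, which is impossible in dimension $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Upper}]
By Landazuri and Seitz \cite{LaSe}, for $q\ge4$ every non-trivial projective representation of $\PSU_4(q)$ has degree at least $(q^4-1)/(q+1)=(q-1)(q^2+1)$.

Fix a plane $E$ and put $X=\{g\in G:\dim(E\cap g^{-1}E)=1\}$. Exactly $q(q^2+1)$ planes meet $E$ in dimension one, so
$$
\mu(X)=\frac{q(q^2+1)}{(q+1)(q^3+1)}.
$$
Let $\eta$ be the quadratic character of $\F_{q^2}^\times$. Choose $\chi:E\setminus\{0\}\to\{\pm1\}$ with $\chi(cv)=\eta(c)\chi(v)$ for all $c$ and $v$. For $g\in X$, take a non-zero $v\in E\cap g^{-1}E$ and set
$$
\varepsilon(g)=\chi(v)\chi(gv).
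$$
This does not depend on $v$, and $\varepsilon(g^{-1})=\varepsilon(g)$. Thus $A=\{g\in X:\varepsilon(g)=-1\}$ is symmetric.

Suppose that $g,k,gk\in X$. The planes $E$, $k^{-1}E$ and $(gk)^{-1}E$ pairwise meet in dimension one. By Lemma \ref{L:Triangle} there is $v\ne0$ with $v,kv,gkv\in E$, whence $\varepsilon(gk)=\varepsilon(g)\varepsilon(k)$. Therefore $A$ is product-free.

Next, let $g\in X$ and $v$ be as above, and let $s$ be a uniformly random element of the stabilizer of $E$. Then $sg\in X$, with the same vector $v$, and $sgv$ is uniform in $E\setminus\{0\}$. So $\varepsilon(sg)=-1$ with probability $1/2$, and $\mu(A)=\mu(X)/2$. A scalar $c\in G$ satisfies $c^{q+1}=1$, hence $\eta(c)=1$. It follows that $A$ is a union of cosets of the centre, and so descends to $\PSU_4(q)$.

For the last assertion, take the least prime $q\ge 5$ with $(q-1)(q^2+1)\ge d$. By the prime number theorem, $q=(1+o(1))d^{1/3}$.
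\end{proof}

\section{Moments of matrix coefficients}\label{S:Mom}

\subsection{Preliminaries}
From now on, until Section \ref{S:SL}, we fix an odd prime power $q$ and assume that $n$ is large in terms of $q$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $q$.

Let $F=\F_{q^2}$, with conjugation $\bar c=c^q$. Let $V=F^n$ carry a non-degenerate Hermitian form $h$, linear in the first variable. Put
$$
G=\SU_n(q),\qquad D=|V|=q^{2n},\qquad \cH=\mathbb C^V.
$$
The space $\cH$ has the orthonormal basis $(\delta_x)_{x\in V}$ and carries the representation $\pi(g)\delta_x=\delta_{gx}$. By Witt's theorem, two tuples of at most $20$ vectors lie in the same $G$-orbit if and only if they have the same linear relations and the same Gram matrix. Each non-zero orbit on $V$ has size $\asymp D$.

We write $\|\cdot\|$ for both the Euclidean norm and the Hilbert--Schmidt norm. For a unitary representation $\rho$, of degree $d_\rho$, and a non-empty set $B\subseteq G$, let $\rho(B)=\E_{g\in B}\rho(g)$. In particular, $J=\pi(G)$ is the projection onto the invariant vectors. Parseval's identity reads
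\begin{equation}\label{E:Parseval}
\sum_{\rho\text{ irreducible}}d_\rho\|\rho(B)\|^2=\mu(B)^{-1}.
\end{equation}

We need the following known results. For $(i)$ see \cite{Ger,TiZa}. Part $(ii)$ is \cite[Theorem 1.3]{GLT}.

\begin{fact}\label{F:Levels}
Let $\tau(g)=(-1)^n(-q)^{\dim\ker(g-1)}$.
\begin{enumerate}[$(i)$]
\item The function $\tau$ is the character of a representation $\omega$ of $G$, the Weil representation, which has no trivial constituent.
\item Let $j$ be least such that the irreducible representation $\rho$ occurs in $\tau^j$. Then $d_\rho\ge q^{j(n-j)}/(2q+2)$, and $d_\rho>\frac23q^{n^2/4-3}$ if $j\ge n/2$.
\end{enumerate}
\end{fact}

Note that $\omega$ has degree $D^{1/2}$ and that $\tau^2$ is the character of $\pi$. Hence $d(G)\asymp D^{1/2}$, and the irreducible representations occurring in neither $\omega$ nor $\pi$ have degree $\gtrsim D^{3/2}$.

\subsection{Weyl operators}
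We describe the invariants of $\pi^{\otimes t}$ by isotropic subspaces, in the spirit of Gross, Nezami and Walter \cite{GNW}. Fix a non-trivial additive character $\psi$ of $\F_q$, and let $x\cdot y=\mathrm{Tr}_{F/\F_q}h(x,y)$. For $k=(u,v)\in V^2$ define a unitary operator on $\cH$ by
$$
(U(k)f)(z)=\psi\big((z-u/2)\cdot v\big)f(z-u).
$$
Direct computation gives
$$
U(k)U(k')=\psi(\tfrac12[k,k'])\,U(k+k'),\qquad\text{where } [k,k']=u'\cdot v-u\cdot v'.
$$
Moreover $\pi(g)U(k)\pi(g)^{-1}=U(gk)$, and $\tr U(k)=0$ for $k\ne0$.

Identify $V^2$ with $W\otimes_FV$, where $W=F^2$ carries the non-degenerate skew-Hermitian form $\phi((a,b),(a',b'))=b\bar a'-a\bar b'$. Then
$$
[w\otimes x,w'\otimes x']=\mathrm{Tr}_{F/\F_q}\big(\phi(w,w')h(x,x')\big).
$$
Let $\cL$ be the set of the $q+1$ isotropic lines of $W$. For $\ell\in\cL$ and $x\in V$ define $e^\ell_x\in\cH$ as follows. If $\ell=F(0,1)$, let $e^\ell_x=\delta_x$. If $\ell=F(1,s)$ with $s\in\F_q$, let
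$$
e^\ell_x(z)=D^{-1/2}\psi\big(s\,h(z,z)+z\cdot x\big).
$$
For each $\ell$, the vectors $e^\ell_x$ form an orthonormal basis of joint eigenvectors of $U(\ell\otimes V)$, with distinct characters, and $e_0^\ell$ has the trivial character. Complex conjugation permutes these $q+1$ bases. We also have
\begin{equation}\label{E:Bases}
\pi(g)e^\ell_x=e^\ell_{gx}\qquad\text{and}\qquad |\langle e^\ell_x,e^{\ell'}_y\rangle|=D^{-1/2}\quad(\ell\ne\ell'),
\end{equation}
the latter by the evaluation of Gauss sums.

Let $t\le20$. Give $W^t$ the orthogonal sum form, and let $W^t\otimes V$ act on $\cH^{\otimes t}=\mathbb C^{V^t}$ by tensor products of Weyl operators. If $S\le W^t$ is totally isotropic, then $U$ is an ordinary representation of $S\otimes V$. So $\Pi_S=\E_{k\in S\otimes V}U(k)$ is an orthogonal projection. It has rank $D^{t-\dim S}$ and commutes with $G$.

Let $\cT_t$ be the set of totally isotropic subspaces of $W^t$ of dimension $t$. Its size is $O(1)$, and $\partial(T,T')=t-\dim(T\cap T')$ is a metric on it. For $T\in\cT_t$ write $\Pi_T=v_Tv_T^*$ with $v_T$ a unit vector. As $G$ is perfect, $v_T$ is $G$-invariant.

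\begin{lemma}\label{L:Inv}
The vectors $v_T$ span the $G$-invariant vectors of $\cH^{\otimes t}$, and $|\langle v_T,v_{T'}\rangle|=D^{-\partial(T,T')/2}$. Moreover,
$$
\E_{g\in G}\,\pi(g)^{\otimes t}=\sum_{T,T'}c_{T,T'}\,v_Tv_{T'}^*\qquad\text{with } |c_{T,T'}|\lesssim D^{-\partial(T,T')/2}.
$$
\end{lemma}
\begin{proof}
By Witt's theorem, M\"obius inversion and Fourier inversion, the invariant functions on $V^t$ are spanned by the functions
$$
f(z)=1_{C\otimes V}(z)\,\psi(Q(z)),\qquad Q(z)=\sum_{i,j}s_{ij}h(z_i,z_j),
$$
where $C\le F^t$ and $s$ is a Hermitian matrix. Let $C^\perp$ be the orthogonal complement for the standard Hermitian form. Then
$$
T=\{(a,as+b):a\in C,\ b\in C^\perp\}\le F^t\oplus F^t=W^t
$$
belongs to $\cT_t$. The identity $Q(z)-Q(z-u)=\sum_i(z_i-u_i/2)\cdot(us)_i$ shows that $U(T\otimes V)$ fixes $f$. So $f$ is a multiple of $v_T$.

The Weyl operators are orthogonal to each other, so
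$$
|\langle v_T,v_{T'}\rangle|^2=\tr(\Pi_T\Pi_{T'}^*)=D^{-2t}D^{\dim(T\cap T')}D^t=D^{-\partial(T,T')}.
$$
Thus the Gram matrix of the $v_T$ is $I+Z$ with $Z=O(D^{-1/2})$, and $(c_{T,T'})$ is its inverse. By the triangle inequality for $\partial$, the $(T,T')$ entry of $Z^r$ has modulus at most $|\cT_t|^rD^{-\max(r,\partial(T,T'))/2}$. Summing the Neumann series gives the bound.
\end{proof}

\subsection{A moment inequality}
For an operator $Y$ on $\cH$, put $f_Y(g)=\tr(\pi(g)Y^*)$ and
$$
\kappa(Y)=\max\Big\{D^{-1/2}\|Y\|,\ \max_{\ell,x,y}|\langle Ye^\ell_x,e^\ell_y\rangle|\Big\}.
$$
The next result plays the role that global hypercontractivity plays in \cite{KLM} and \cite{EKL}.

\begin{proposition}\label{P:Moment}
We have $(\E_{g\in G}|f_Y(g)|^{20})^{1/20}\lesssim\kappa(Y)$. Consequently, if $\mu(B)\ge D^{-1/2}$, then $\E_{g\in B}|f_Y(g)|\lesssim D^{1/40}\kappa(Y)$.
\end{proposition}
\begin{proof}
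The second assertion follows from the first by H\"older's inequality. Since $\kappa(\bar Y)=\kappa(Y)$, we may assume that $Y$ is a real matrix. Let $t=20$ and $\kappa=\kappa(Y)$. By Lemma \ref{L:Inv}, it suffices to show that
\begin{equation}\label{E:Goal}
|\langle Y^{\otimes t}v_{T'},v_T\rangle|^2\le D^{\partial(T,T')}\kappa^{2t}\qquad (T,T'\in\cT_t).
\end{equation}

Let $T_j=T\cap(W^j\oplus0)$, viewed inside $W^j$, and let $K_j\le W$ be its projection to the $j$th coordinate. Define $T'_j$ and $K'_j$ likewise. Put $Y_j=\Pi_{T_j}Y^{\otimes j}\Pi_{T'_j}$ and $Y_0=1$. The left side of \eqref{E:Goal} is $\|Y_t\|^2$. Filtering $T\cap T'$ by the subspaces $W^j\oplus 0$ shows that $\dim(T\cap T')\le\sum_j\dim(K_j\cap K'_j)$. So it is enough to prove that
\begin{equation}\label{E:Step}
\|Y_j\|^2\le D^{1-\dim(K_j\cap K_j')}\kappa^2\,\|Y_{j-1}\|^2.
\end{equation}

Write $K=K_j$ and $K'=K'_j$. Choose linear maps $\sigma:K\to W^{j-1}$ and $\sigma':K'\to W^{j-1}$ whose graphs lie in $T_j$ and $T'_j$ respectively. The group $\Gamma=(K\otimes V)\times(K'\otimes V)$ has projective unitary representations on operators, given by
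$$
\lambda_1(k,k')Z=U(\sigma k)ZU(\sigma'k')^*\quad\text{and}\quad\lambda_2(k,k')Z=U(k)ZU(k')^*.
$$
The two graphs are totally isotropic, so $\lambda_1\otimes\lambda_2$ is an ordinary representation. As $T_j$ is the direct sum of $T_{j-1}$ and the graph of $\sigma$, and similarly for $T_j'$, the operator $Y_j$ is the orthogonal projection of $Y_{j-1}\otimes Y$ onto the $\Gamma$-invariants.

Suppose first that $K=K'=\ell\in\cL$. Then $\lambda_1$ and $\lambda_2$ are ordinary representations, and the operators $e^\ell_y(e^\ell_x)^*$ are eigenvectors of $\lambda_2$ with distinct characters. Hence
$$
Y_j=\sum_{x,y}\langle Ye^\ell_x,e^\ell_y\rangle\,Z_{x,y}\otimes e^\ell_y(e^\ell_x)^*,
$$
where the $Z_{x,y}$ are the components of $Y_{j-1}$ in distinct eigenspaces of $\lambda_1$. So $\|Y_j\|^2\le\kappa^2\|Y_{j-1}\|^2$, which is \eqref{E:Step}.

In the remaining cases, let $K_0=0$ if $K\in\cL$, and $K_0=K$ otherwise. Define $K_0'$ likewise. Both subspaces are non-degenerate. Put $\nu=\frac12(\dim K_0+\dim K_0')$. Then $\dim(K\cap K')\le\nu$. Indeed, this is clear if $K\cap K'$ is $0$ or $W$. If it is a line, then either one of $K,K'$ is $W$, or both are the same non-isotropic line.

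The subgroup $\Gamma_0=(K_0\otimes V)\times(K'_0\otimes V)$ has order $D^{2\nu}$. On it, the commutator pairings of $\lambda_1$ and $\lambda_2$ are inverse to each other and non-degenerate. Hence all irreducible constituents of $\lambda_i|_{\Gamma_0}$ have degree $D^\nu$. Schur orthogonality and the triangle inequality give
$$
\E_{\gamma\in\Gamma_0}|\langle\lambda_i(\gamma)Z,Z\rangle|^2\le D^{-\nu}\|Z\|^4
$$
for every $Z$. Projecting onto the larger space of $\Gamma_0$-invariants and using the Cauchy--Schwarz inequality, we get
$$
\|Y_j\|^2\le\E_{\gamma\in\Gamma_0}\langle\lambda_1(\gamma)Y_{j-1},Y_{j-1}\rangle\langle\lambda_2(\gamma)Y,Y\rangle\le D^{-\nu}\|Y_{j-1}\|^2\|Y\|^2.
$$
Since $\|Y\|^2\le D\kappa^2$, this proves \eqref{E:Step}.
\end{proof}

\section{Small representations}\label{S:Small}

\subsection{Reduction to the action on vectors}
Let $N$ be the number of $T\in\cT_2$ with $T\cap(W\oplus0)=0$. It depends only on $q$, and $N\ge1$, as the graph of $(a,b)\mapsto(a,-b)$ shows.

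\begin{lemma}\label{L:Mult}
If a non-trivial irreducible representation $\rho$ occurs in $\pi$ with multiplicity $m_\rho\ge1$, then $d_\rho=(1+O(D^{-1/2}))\,m_\rho D/N$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:Inv}, the positive operators $\E_g\pi(g)^{\otimes2}$ and $\sum_{T\in\cT_2}\Pi_T$ bound each other up to factors $1+O(D^{-1/2})$. The same is then true of their partial traces over the second tensor factor.

The first partial trace is $\E_g\tr(\pi(g))\pi(g)$, which acts on the $\rho$-isotypic component as the scalar $m_\rho/d_\rho$. The partial trace of $\Pi_T$ is $D^{-1}\sum_{k\in T_1\otimes V}U(k)$, where $T_1=T\cap(W\oplus0)$. This equals $I/D$ if $T_1=0$, and $e^\ell_0(e^\ell_0)^*$ if $T_1=\ell\in\cL$. As $e_0^\ell$ is $G$-invariant, the second partial trace acts on the $\rho$-isotypic component as $N/D$.
\end{proof}

Although the Weil representation determines $d(G)$, it hardly correlates with large sets.

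\begin{lemma}\label{L:Weil}
If $\mu(B)\ge D^{-1/2}$, then $\|\omega(B)\|^2\lesssim D^{-19/40}$.
\end{lemma}
\begin{proof}
Since $|\tau|^2$ is the character of $\pi$, we may identify $\cH$, unitarily and equivariantly, with the space of operators on the space of $\omega$. Under this identification $e^\ell_x$ becomes an operator $X$ with $\|X\|=1$ which commutes with the stabilizer $G_x$.

Let $H\cong\SU_{n-2}(q)$ be the pointwise stabilizer of a non-degenerate two-dimensional subspace containing $x$. The restriction of $\tau$ to $H$ is $q^2$ times the Weil character of $H$. By Fact \ref{F:Levels}, every eigenspace of $X^*X$ therefore has dimension $\gtrsim D^{1/2}$. So $X$ has operator norm $\lesssim D^{-1/4}$.

Put $M=\omega(B)$ and let $Y$ be the map $X\mapsto MXM^*$. Then $\|Y\|=\|M\|^2$. If $X$ and $X'$ correspond to two of the basis vectors, then
$$
|\langle YX,X'\rangle|=|\tr(MXM^*X'^*)|\lesssim D^{-1/2}\|M\|^2.
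$$
Thus $\kappa(Y)\lesssim D^{-1/2}\|M\|^2$. Moreover $f_Y(g)=|\tr(\omega(g)M^*)|^2$. Proposition \ref{P:Moment} now gives
$$
\|M\|^4=\big|\E_{g\in B}\tr(\omega(g)M^*)\big|^2\le\E_{g\in B}f_Y(g)\lesssim D^{1/40-1/2}\|M\|^2.\qedhere
$$
\end{proof}

For operators on $\cH$ define $\Lambda(X,Y,Z)=D\tr(XYZ^*)$. We shall often use that $|\Lambda(X,Y,Z)|\le D\|X\|\|Y\|\|Z\|$.

\begin{proposition}\label{P:Reduce}
Let $\lambda\ge1$, and let $A_1,A_2,A_3\subseteq G$ have density at least $\lambda D^{-1/2}$, with $A_1A_2\cap A_3=\emptyset$. Put $M_i=\pi(A_i)-J$. Then $\|M_i\|\lesssim D^{-1/4}$ and
$$
\Lambda(M_1,M_2,M_3)=-N+O(\lambda^{-3/2}+D^{-1/5}).
$$
\end{proposition}
\begin{proof}
The bound on $\|M_i\|$ follows from \eqref{E:Parseval} and Lemma \ref{L:Mult}. The character of the regular representation vanishes on $A_1A_2A_3^{-1}$, so
$$
0=\sum_{\rho\text{ irreducible}} d_\rho\tr\big(\rho(A_1)\rho(A_2)\rho(A_3)^*\big).
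$$
The trivial representation contributes $1$. The constituents of $\omega$, which are too small to occur in $\pi$, contribute
$$
\lesssim D^{1/2}\prod_i\|\omega(A_i)\|\lesssim D^{-17/80}
$$
by Lemma \ref{L:Weil}. By Lemma \ref{L:Mult}, the non-trivial constituents of $\pi$ contribute
$$
N^{-1}\Lambda(M_1,M_2,M_3)+O\Big(D^{1/2}\prod_i\|M_i\|\Big),
$$
and the error is $O(D^{-1/4})$. Every other $\rho$ has $d_\rho\gtrsim D^{3/2}$, so that $\|\rho(A_1)\|^2\lesssim D^{-3/2}\mu(A_1)^{-1}$. By \eqref{E:Parseval} and the Cauchy--Schwarz inequality, these representations contribute $\lesssim D^{-3/4}\prod_i\mu(A_i)^{-1/2}\le\lambda^{-3/2}$.
\end{proof}

\subsection{Cosets of stabilizers}
A \emph{cell} is a non-empty set of the form $G_{x\to y}=\{g\in G:gx=y\}$ with $x\ne0$. It has density $\asymp1/D$, and $G_{cx\to cy}=G_{x\to y}$ for all $c\in F^\times$.

\begin{lemma}\label{L:Cell}
If $B\subseteq G_{x\to y}$ and $|B|=\theta|G_{x\to y}|>0$, then
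$$
\Big\|\pi(B)-J-\sum_{\ell\in\cL}\sum_{c\in F^\times}e^\ell_{cy}(e^\ell_{cx})^*\Big\|\lesssim(\theta D)^{-1/2}.
$$
\end{lemma}
\begin{proof}
Translating on the left, we may assume that $y=x$. Let $H\le G_x$ be as in the proof of Lemma \ref{L:Weil}. If $x$ is not isotropic, then $G_x\cong\SU_{n-1}(q)$ is quasisimple. If $x$ is isotropic, then $G_x=P\rtimes H$, where $P$ is a Heisenberg group and $P/[P,P]$ is the natural module of $H$. In both cases the normal closure of $H$ is $G_x$.

Now $\pi|_H$ is a multiple of the permutation representation of $H$ on $F^{n-2}$. By Lemma \ref{L:Mult} applied to $H$, every non-trivial constituent of $\pi|_{G_x}$ has degree $\gtrsim D$, and hence multiplicity $O(1)$. Parseval's identity in $G_x$ then yields
$$
\|\pi(B)-\pi(G_x)\|^2\lesssim(\theta D)^{-1}.
$$

By Witt's theorem, the $G_x$-orbit of a vector $z\notin Fx$ is determined by $h(z,z)$ and $h(z,x)$. So the $G_x$-invariant vectors are spanned by the $e^\ell_{cx}$ with $\ell\in\cL$ and $c\in F$, and the $G$-invariant ones by those with $c=0$. By \eqref{E:Bases}, these boundedly many vectors are orthonormal up to $O(D^{-1/2})$. Thus $\pi(G_x)-J$ equals $\sum_\ell\sum_{c\ne0}e^\ell_{cx}(e^\ell_{cx})^*$ up to an error of norm $O(D^{-1/2})$.
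\end{proof}

\section{Product-free sets in large rank}\label{S:Rank}

\subsection{Unitary groups}\label{S:SU}
The idea is to choose three subsets of a given product-free set so that every potentially negative term of $\Lambda$ is small.

\begin{proof}[Proof of Theorem \ref{T:Lower}]
The lower bound is Kedlaya's theorem, applied to a non-trivial orbit on $V$. For the upper bound, suppose that $A$ is product-free and $\mu(A)\ge LD^{-1/2}$. We derive a contradiction when $L$ and $n$ are large in terms of $q$. This suffices, since the remaining values of $n$ can be absorbed in $C_q$. Implicit constants do not depend on $L$.

As long as what remains of $A$ has relative density greater than $D^{-1/5}$ in some cell, remove its intersection with that cell. This partitions $A$ into a remainder $A_0$ and \emph{pieces}, no cell being used twice. A piece $B$ has relative density $\theta_B>D^{-1/5}$ in its cell $G_{x_B\to y_B}$. Its \emph{mass} satisfies
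\begin{equation}\label{E:Mass}
|B|/|A|\lesssim\theta_BL^{-1}D^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 1: the remainder is small.}
Suppose that $|A_0|\ge|A|/2$, and put $M=\pi(A_0)-J$. By \eqref{E:Bases},
$$
\langle Me^\ell_x,e^\ell_y\rangle=\Prob_{g\in A_0}(gx=y)-\Prob_{g\in G}(gx=y).
$$
This vanishes for $x=0$. Otherwise it is $O(D^{-7/10})$, because $A_0$ has relative density at most $D^{-1/5}$ in every cell. By Proposition \ref{P:Moment},
$$
\|M\|^2=\E_{g\in A_0}f_M(g)\lesssim D^{1/40}\big(D^{-1/2}\|M\|+D^{-7/10}\big).
$$
Hence $\|M\|^2\lesssim D^{-27/40}$ and $|\Lambda(M,M,M)|\lesssim D^{-1/80}$, contrary to Proposition \ref{P:Reduce}. So the pieces have total mass at least $1/2$.

\smallskip\noindent\emph{Step 2: choosing three subsets.}
Let $a(x)$ be the total mass of the pieces with $x_B\in Fx$, and $b(y)$ that of the pieces with $y_B\in Fy$. Each of $a$ and $b$ exceeds $D^{-1/4}$ on at most $D^{1/4}$ lines, and each pair of lines accounts for at most $q^2-1$ pieces. By \eqref{E:Mass}, the pieces for which both $a(x_B)$ and $b(y_B)$ exceed $D^{-1/4}$ have total mass $O(1/L)$, which is less than $1/4$.

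Replacing $A$ by $A^{-1}$ exchanges the roles of $a$ and $b$. So we may assume that there is a family $\cB$ of pieces, of total mass at least $1/16$, with $b(y_B)\le D^{-1/4}$ for all $B\in\cB$, and satisfying one of the following:
\begin{enumerate}[$(i)$]
\item $a(x_B)\le1/L$ for all $B\in\cB$;
\item $a(x_B)>1/L$ for all $B\in\cB$.
\end{enumerate}
Let $\theta$ be a median of the numbers $\theta_B$ for $B\in\cB$, weighted by mass. Let $A_1=A_2$ be the union of the $B\in\cB$ with $\theta_B\ge\theta$, and let $A_3$ be the union of those with $\theta_B\le\theta$. Each $A_i$ has size at least $|A|/32$. With $M_i=\pi(A_i)-J$, Proposition \ref{P:Reduce} gives
\begin{equation}\label{E:Neg}
\Lambda(M_1,M_2,M_3)\le-1/2.
\end{equation}

Define a matrix $p_i$ by $p_i(cy_B,cx_B)=|B|/|A_i|$ for the pieces $B\subseteq A_i$ and $c\in F^\times$, all other entries being zero. Put
$$
a_i(x)=\sum_yp_i(y,x)\qquad\text{and}\qquad b_i(y)=\sum_xp_i(y,x).
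$$
Each of $p_i$, $a_i$ and $b_i$ has total sum $q^2-1$, and $\max b_i\lesssim D^{-1/4}$. Let
$$
P_i^\ell=\sum_{x,y}p_i(y,x)\,e^\ell_y(e^\ell_x)^*,\qquad Q_i=\sum_{\ell\in\cL}P_i^\ell,\qquad R_i=M_i-Q_i.
$$
From \eqref{E:Mass}, Lemma \ref{L:Cell} and the triangle inequality we obtain
\begin{equation}\label{E:Norms}
\begin{aligned}
\|Q_1\|^2,\|Q_2\|^2&\lesssim L^{-1}D^{-1/2},&\qquad \|p_3\|^2,\|Q_3\|^2&\lesssim\theta L^{-1}D^{-1/2},\\
\|R_1\|,\|R_2\|&\lesssim(\theta D)^{-1/2}\le D^{-2/5},& \|R_3\|&\lesssim D^{-2/5}.
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 3: the terms involving $R_1$ or $R_2$.}
By trilinearity,
\begin{align*}
\Lambda(M_1,M_2,M_3)={}&\Lambda(Q_1,Q_2,M_3)+\Lambda(R_1,Q_2,Q_3)+\Lambda(Q_1,R_2,Q_3)\\
&+\Lambda(R_1,Q_2,R_3)+\Lambda(Q_1,R_2,R_3)+\Lambda(R_1,R_2,M_3).
\end{align*}
By \eqref{E:Norms}, the last three terms are $O(D^{1-4/5-1/4})=O(D^{-1/20})$. The second and third terms are
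$$
\lesssim D\,(\theta D)^{-1/2}\,\theta^{1/2}L^{-1}D^{-1/2}=1/L.
$$
The cancellation of $\theta$ here is the reason for splitting $\cB$ at its median.

\smallskip\noindent\emph{Step 4: the first term.}
It is the sum of $\Lambda(P_1^\ell,P_2^{\ell'},M_3)$ over $\ell,\ell'\in\cL$. For $\ell=\ell'$ we use positivity:
\begin{align*}
\Lambda(P_1^\ell,P_2^\ell,M_3)&=D\sum_{x,y,z}p_1(z,y)p_2(y,x)\big(\Prob_{g\in A_3}(gx=z)-\Prob_{g\in G}(gx=z)\big)\\
&\ge-O\Big(\sum_ya_1(y)b_2(y)\Big)\ge-O(D^{-1/4}).
\end{align*}

Now let $\ell\ne\ell'$. By \eqref{E:Bases}, the coefficient of $e^\ell_z(e^{\ell'}_x)^*$ in $P_1^\ell P_2^{\ell'}$ has modulus at most $D^{-1/2}b_1(z)a_2(x)$. Thus
$$
\|P_1^\ell P_2^{\ell'}\|\le D^{-1/2}\|b_1\|\|a_2\|\lesssim D^{-5/8},
$$
and so $|\Lambda(P_1^\ell,P_2^{\ell'},R_3)|\lesssim D^{1-5/8-2/5}=D^{-1/40}$. It remains to bound, for each $\ell''\in\cL$, the quantity $\Sigma=\Lambda(P_1^\ell,P_2^{\ell'},P_3^{\ell''})$, which equals
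$$
D\sum p_1(z,y)\,p_2(y',x)\,p_3(z',x')\,\langle e^{\ell'}_{y'},e^\ell_y\rangle\langle e^\ell_z,e^{\ell''}_{z'}\rangle\langle e^{\ell''}_{x'},e^{\ell'}_x\rangle,
$$
the sum being over all six variables.

If $\ell,\ell',\ell''$ are distinct, then $|\Sigma|\lesssim D^{-1/2}$. If $\ell''=\ell$, then only $z'=z$ contributes, and $|\Sigma|\le\sum_zb_1(z)b_3(z)\lesssim D^{-1/4}$.

Finally, let $\ell''=\ell'$, so that only $x'=x$ contributes. In case $(i)$ we have $|\Sigma|\le\sum_xa_2(x)a_3(x)\lesssim1/L$. In case $(ii)$ the vectors $x_B$, for $B\in\cB$, lie on at most $L$ lines. So \eqref{E:Mass} gives $\max b_1\lesssim D^{-1/2}$, and hence $\|b_1\|\lesssim D^{-1/4}$. Put $u_x=\sum_{z'}p_3(z',x)e^{\ell'}_{z'}$, so that $\sum_x\|u_x\|^2=\|p_3\|^2$. Bounding the first inner product by $D^{-1/2}$ and applying the Cauchy--Schwarz inequality twice, we get
$$
|\Sigma|\le D^{1/2}\sum_xa_2(x)\sum_zb_1(z)|\langle e^\ell_z,u_x\rangle|\le D^{1/2}\|b_1\|\|a_2\|\|p_3\|\lesssim L^{-1/2}.
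$$

Altogether, $\Lambda(M_1,M_2,M_3)\ge-O(L^{-1/2}+D^{-1/40})$, which contradicts \eqref{E:Neg}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Main}]
We may assume that $d$ is large. The first estimate follows from \eqref{E:Known} and Theorem \ref{T:Upper}.

For the second, let $n$ be largest with $3^n\le d$. The centre of $\SU_n(3)$ has order at most $4$, and $|\tau|=1$ on its non-trivial elements. So it fixes a non-zero subspace of the Weil representation, and Fact \ref{F:Levels} gives $d(\PSU_n(3))\le3^n\le d$. Product-free sets lift from quotients, so Theorem \ref{T:Lower} gives $\beta(\PSU_n(3))\le C_33^{-n}\le3C_3/d$. The matching lower bound is in \eqref{E:Known}.
\end{proof}

\subsection{Special linear groups}\label{S:SL}
Here the same argument applies, with some simplifications.

\begin{proof}[Proof of Theorem \ref{T:SL}]
The lower bound is again Kedlaya's. Now let $q$ be any prime power, $F=\F_q$, $V=F^n$, $D=q^n$ and $G=\SL_n(q)$ with $n$ large. Define $\cH$, $\pi$ and $J$ as before. We go through the changes.

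For $(u,\xi)\in V\times V^*$, let $(U(u,\xi)f)(z)=\psi(\xi(z))f(z-u)$. Take $W=F^2$, and let $\cL$ consist of its two coordinate axes. The corresponding bases are $(\delta_x)_{x\in V}$ and $(D^{-1/2}\psi\circ\xi)_{\xi\in V^*}$, and they satisfy \eqref{E:Bases}. We consider only split subspaces $S=C\oplus C'$ of $W^t=F^t\oplus F^t$, for which $S\otimes V$ means $(C\otimes V)\times(C'\otimes V^*)$. Such a subspace is called totally isotropic if $C$ and $C'$ are orthogonal for the standard bilinear form, and then $U$ is an ordinary representation of $S\otimes V$.

Thus $\cT_t$ consists of the subspaces $T=C\oplus C^\perp$, and $v_T$ is the normalized indicator function of $C\otimes V$. These functions span the invariants, since the orbit of a tuple is determined by its linear relations. The rest of the proof of Lemma \ref{L:Inv} is unchanged. So is the proof of Proposition \ref{P:Moment}, where $K$ and $K'$ are now $0$, $W$ or an axis, and $\sigma,\sigma'$ are chosen to respect the splitting. Lemma \ref{L:Mult} holds with the same proof, and $N=q-1$.

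By \cite[Theorem 1.3]{GLT}, an irreducible representation that first occurs in $\pi^{\otimes j}$ has degree at least $q^{j(n-j)}/(q-1)$, and more than $\frac23q^{n^2/4-3}$ if $j\ge n/2$. So those not occurring in $\pi$ have degree $\gtrsim D^2$. Proposition \ref{P:Reduce} follows as before, and Lemma \ref{L:Weil} is not needed.

There are now two kinds of cells $G_{x\to y}$, according to whether $x$ and $y$ lie in $V$ or in $V^*$. For $0\ne x\in V$, the group $G_x=F^{n-1}\rtimes\SL_{n-1}(q)$ is the normal closure of $\SL_{n-1}(q)$, so its non-trivial irreducible representations have degree $\gtrsim D$. Its invariant vectors in $\cH$ are spanned by the constants and the $\delta_{cx}$. Hence Lemma \ref{L:Cell} holds for cells of the first kind, with the sum over $\cL$ replaced by the single basis $(\delta_x)$.

We decompose $A$ using cells of both kinds, and Step 1 is unchanged. The pieces of one kind have total mass at least $1/4$. After applying the inverse-transpose automorphism if necessary, these are of the first kind, and we discard the others. Steps 2 to 4 then go through with the lower bounds on masses halved. Each $Q_i$ now involves a single basis, so the terms with $\ell\ne\ell'$ do not arise.
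\end{proof}

\subsection{An example}
In the alternating groups, the exponent $1/2$ persists for three different sets \cite{Eb,KLM}. This fails for linear groups, so the choices made above are needed.

\begin{example}\label{Ex}
Let $G=\SL_{3k}(2)$. Fix a subspace $E\le V^*$ of dimension $k$, a non-zero linear form $\lambda$ on $E$, and a non-zero vector $x_0\in V$. Put
$$
S=\{x\in V:\xi(x)=\lambda(\xi)\text{ for all }\xi\in E\},
$$
and let $A_1=\{g:gS\cap S=\emptyset\}$ and $A_2=A_3=\{g:gx_0\in S\}$. Then $A_1A_2\cap A_3=\emptyset$ and $\mu(A_2)\asymp2^{-k}$.

An element $g$ lies in $A_1$ as soon as $g\xi=\xi'$ for some non-zero $\xi,\xi'\in E$ with $\lambda(\xi)\ne\lambda(\xi')$. There are $\asymp2^{2k}$ such events, each of probability $\asymp2^{-3k}$, and any two hold together with probability $O(2^{-6k})$. By inclusion-exclusion, $\mu(A_1)\gtrsim2^{-k}$. So all three sets have density $\gtrsim d(G)^{-1/3}$, whereas $\beta(G)\asymp d(G)^{-1/2}$ by Theorem \ref{T:SL}.
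\end{example}

\end{document}
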